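\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Structure and Compactness of Spin Manifolds\\
with Scalar Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ar}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\maketitle

\begin{abstract}
We study closed spin manifolds of dimension $n\geq3$ with bounded volume whose
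scalar curvature and entropy are bounded below. Such a manifold can be cut along
hypersurfaces of uniformly bounded area into almost Euclidean pieces and a
remainder, on which the Dirac operator behaves as if scalar curvature were very
large. Every sequence of such manifolds whose Dirac spectrum does not escape to
infinity subconverges, together with its eigenspinors, to an $n$-dimensional
rectifiable Riemannian space. No quantity is assumed to be small.
\end{abstract}

\section{Introduction}
Let $(M^n,g)$ be a Riemannian spin manifold whose scalar curvature $R$ is bounded
below. We ask how much of the geometry of $M$ this bound controls. For
asymptotically flat manifolds with $R\geq0$, Bray and Finster~\cite{BF} ($n=3$)
and Finster and Kath~\cite{FK} (all $n$) used Witten's spinors to estimate the
curvature tensor. Their estimates hold outside an exceptional set, whose volume is
bounded in terms of the mass and the isoperimetric constant. The regime of small
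mass is now well understood. Dong and Song~\cite{DS} ($n=3$) and Wang and
Zhang~\cite{WZ} (all $n$) showed that the manifold is almost Euclidean outside a
set of small boundary area; see also~\cite{BX}. These results are perturbative.
They say nothing about the exceptional set itself.

The non-perturbative question, raised by Gromov and Sormani~\cite{Gr,So}, is
whether lower bounds on scalar curvature admit a compactness and structure theory,
as lower bounds on Ricci curvature do~\cite{CC}. Compactness has been proved in
symmetric or conformal classes~\cite{PTW,TW,ATW}. Mazurowski and Yao~\cite{MY}
showed that the curvature bound passes to certain weak limits which are assumed to
be smooth. The closest result to ours is due to Lee, Naber and
Neumayer~\cite{LNN}. They obtain rectifiable Riemannian limits in all dimensions,
provided that scalar curvature and Perelman's entropy are bounded below by a
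\emph{small} constant. Their examples, and those of Kazaras and Xu~\cite{KX}, show
that distance functions can degenerate even then. In this paper we treat spin
manifolds with \emph{arbitrary} lower bounds.

The main difficulty is that there is no volume comparison, no Bochner inequality
and no model to perturb from. Our substitute comes from the following observation.
If $\psi$ is a parallel spinor and $G$ is a Green's function of the Laplacian, then
$\nabla G\cdot\psi$ is a Green's function of the Dirac operator. By the refined
Kato inequality~\cite{Hi,CGH}, the latter is bounded by a sharp multiple of
$G^{(n-1)/(n-2)}$, and this step uses only $R\geq0$. Together these facts give
Colding's sharp gradient estimate~\cite{Co}. We show that on small scales a single
eigenspinor can replace the parallel spinor at most points of its support. A
version of Colding's monotonicity formula then produces $n$ independent
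directions, and the sharp constant rules out multiple sheets. To obtain
coordinates with controlled Hessian we use the Schoen--Yau identity for
graphs~\cite{SY}, as Wang and Zhang~\cite{WZ} do for small mass. Cutting along
level sets follows~\cite{DS}.

To state the results, let $\mu$ denote the volume measure, $\Ar$ the area, $D$ the
Dirac operator and $N=2^{[n/2]}$ the rank of the spinor bundle.
\begin{Def}\label{def:class}
For $n\geq3$ and $A\geq1$, let $\M(n,A)$ be the class of closed connected
Riemannian spin $n$-manifolds with $\mu(M)\leq A$, $R\geq-A$ and
\begin{equation}\label{sob}
\|f\|_{\frac{2n}{n-2}}^2\;\leq\;A\int_M\big(|\nabla f|^2+(R+A+1)f^2\big)\,d\mu
\qquad\text{for all } f\in C^\infty(M).
\end{equation}
An open set $W\subset M$ is called $\eps$-{\em flat} if each of its components has
a smooth embedding $x$ into $\R^n$ with
$(1-\eps)g\leq x^*g_{\R^n}\leq(1+\eps)g$.
\end{Def}
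Given $R\geq-A$, inequality~\eqref{sob} follows, with a larger constant, from a
lower bound on Perelman's entropy $\nu(g,1)$; see~\cite{Ye}. It also follows from
an isoperimetric inequality as in~\cite{FK}.

\begin{Thm}\label{thm1}
For every $\eps>0$ there is a constant $C=C(n,A,\eps)$ such that every
$M\in\M(n,A)$ contains an $\eps$-flat set $W$ with $\Ar(\partial W)\leq C$ and
\begin{equation}\label{thin}
\int_{M\setminus W}|\zeta|^2\,d\mu\;\leq\;
\eps\int_M\big(|D\zeta|^2+|\zeta|^2\big)\,d\mu\qquad\text{for all spinors }\zeta.
\end{equation}
\end{Thm}
Any manifold becomes $\eps$-flat if it is cut finely enough, so the content of the
theorem is the uniform bound on the area of the cuts. Inequality~\eqref{thin} is
what the Weitzenb\"ock formula would give if $R$ were very large on $M\setminus W$.

\begin{Thm}\label{thm2}
Let $(M_i,g_i)\in\M(n,A)$ have Dirac eigenvalues $\lambda_{i,j}$, ordered by
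modulus, and orthonormal eigenspinors $\psi_{i,j}$. Assume that $\lambda_{i,1}$ is
bounded. After passing to a subsequence, there are
\begin{itemize}
\item a countable disjoint union $X=\bigsqcup_\alpha O_\alpha$ of measurable
subsets of $\R^n$, with a measurable Riemannian metric $g$ of positive finite
volume;
\item disjoint open sets $W_{i,\alpha}\subset M_i$, with embeddings into $\R^n$ and
unitary trivializations of the spinor bundle,
\end{itemize}
such that the following holds in these charts.
\begin{enumerate}
\item[(i)] For each $\alpha$, the area of $\partial W_{i,\alpha}$ and the
distortion of the embedding are bounded. The images converge in measure to
$O_\alpha$, and $g_i\to g$ in $L^2$.
\item[(ii)] For each $j$ we have $\lambda_{i,j}\to\lambda_j\in\R$, and
$\psi_{i,j}\to\psi_j$ in $L^2$ in every chart. The $\psi_j$ form an orthonormal
basis of $L^2(X,g;\C^N)$.
\item[(iii)] The $\psi_j$ are approximately differentiable and solve a Dirac
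equation $(c^a\partial_a+b)\psi_j=\lambda_j\psi_j$ almost everywhere. Here
$c^ac^{a'}+c^{a'}c^a=-2g^{aa'}$, and $b\in L^2(O_\alpha)$ for each $\alpha$.
\end{enumerate}
\end{Thm}
By~(ii), the space $X$ is the entire spectral limit. No part of an eigenspinor is
lost, and the limit has full dimension, multiplicity one and a spinor bundle of
full rank. The flat part is large whenever $M$ is large in one of the usual senses.

\begin{Corollary}\label{cor1}
Let $M\in\M(n,A)$.
\begin{enumerate}
\item[(a)] If $|\lambda_1|\leq\Lambda$ (for instance if $\hat A(M)\neq0$), then
$|\lambda_j|\leq C(n,A,\Lambda,j)$ for all $j$. For small $\eps$, the set $W$ of
Theorem~\ref{thm1} has volume at least $c(n,A,\Lambda)>0$.
\item[(b)] If $M$ has a smooth $1$-Lipschitz map of nonzero degree to a closed
oriented Riemannian $n$-manifold $M_0$, then $M$ contains an $\eps$-flat set $W$
with $\mu(W)\geq\vol(M_0)-\eps$ and $\Ar(\partial W)\leq C(n,A,\eps,M_0)$.
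\end{enumerate}
\end{Corollary}

Theorem~\ref{thm1} also describes the exceptional set of~\cite{FK}. There the
spinor operator $P_x=\sum_{j=1}^N\la\psi^j_x,\cdot\,\ra\psi^j_x$ is formed from the
Witten spinors $\psi^j$, and the exceptional set is
$E=\{x:\|1-P_x\|^2\geq\eps\}$.
\begin{Corollary}\label{cor2}
Let $M^n$ be an asymptotically flat spin manifold in the sense of~\cite{FK}, with
$R\geq0$, mass $m>0$ and isoperimetric constant at least $k$. For every $\eps>0$
there is an $\eps$-flat set $W\subset M$ with
\[
\Ar(\partial W)\leq C(n,k,\eps)\,m^{\frac{n-1}{n-2}},\qquad
\int_{E\setminus W}\Tr P_x\,d\mu\leq\eps\,m^{\frac n{n-2}} .
\]
\end{Corollary}

The limit $X$ need not carry all of the volume. The products
$S^{n-1}(\delta)\times S^1(\delta^{1-n})$ have constant volume and lie in one class
$\M(n,A)$, but their Dirac spectrum escapes to infinity as $\delta\to0$. Collapsing
flat tori show that Theorem~\ref{thm2} fails without~\eqref{sob}. We make no claim
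about distance functions or topology, so we do not prove the intrinsic flat
conjecture of~\cite{So}. The constant in Theorem~\ref{thm1} is not effective.

\section{Spinors, the Green's Function}
We collect the analytic consequences of Definition~\ref{def:class}; for spin
geometry see~\cite{LM}. Let $M\in\M(n,A)$. Constants $C,c>0$ depend only on $n$,
$A$ and the other fixed bounds in each statement. We write $(\cdot,\cdot)$ for the
real part of the spinor product, and we use the conventions $X\cdot X=-|X|^2$ and
$\Delta=\Div\nabla$. The Weitzenb\"ock formula $D^2=\nabla^*\nabla+R/4$, Kato's
inequality and~\eqref{sob} give
\begin{equation}\label{ell}
\|\nabla\zeta\|_2+\|\zeta\|_{\frac{2n}{n-2}}\leq C\big(\|D\zeta\|_2+\|\zeta\|_2\big).
\end{equation}
Put
\[
\beta=\frac{n-2}{n-1},\qquad V=\frac\beta4(R+A)+1,\qquad L=-\Delta+V .
\]
By~\eqref{sob}, the heat kernel of $L$ satisfies $K_t\leq Ct^{-n/2}$,
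see~\cite{Da}. By semigroup domination~\cite{HSU},
$|e^{-tD^2}\zeta|\leq e^{Ct}e^{-tL}|\zeta|$. Hence $D$ has at most $C(1+\Lambda)^n$
eigenvalues in $[-\Lambda,\Lambda]$. An $L^2$-normalized eigenspinor $\psi$ with
eigenvalue $|\lambda|\leq\Lambda$ satisfies
\begin{equation}\label{eig}
\|\psi\|_\infty+\|\nabla\psi\|_2+\int_MV|\psi|\;\leq\;C(n,A,\Lambda).
\end{equation}
The last bound follows by integrating
$-\Delta|\psi|+\frac R4|\psi|\leq\lambda^2|\psi|$. Using the eigenvalue count, we
fix $\sigma\in[\frac12,1]$ at distance at least $c$ from the spectrum of $D$.

Let $G_p=G(p,\cdot)>0$ be the Green's function of $L$. For regular values $t$,
\begin{equation}\label{flux}
\int_{\{G_p=t\}}|\nabla G_p|\;=\;1-\int_{\{G_p>t\}}VG_p\;\leq\;1 .
\end{equation}
The function $f=\min((G_p-t)_+,t)$ satisfies $\int(|\nabla f|^2+Vf^2)\leq f(p)=t$.
So~\eqref{sob} gives
\begin{equation}\label{volG}
\mu\{G_p>t\}\leq Ct^{-\frac n{n-2}} .
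\end{equation}
In place of geodesic balls we use the sets $B_r(p)=\{G_p>r^{2-n}\}$, $r\leq1$. They
satisfy $\mu(B_r(p))\leq Cr^n$, and $y\in B_r(p)$ if and only if $p\in B_r(y)$.

\begin{Lemma}\label{poinc}
$\displaystyle\int_M\int_{B_r(p)}|f(y)-f(p)|^2\,dy\,dp\leq Cr^{n+2}\|\nabla f\|_2^2$.
\end{Lemma}
\begin{proof}
Choose $C_1$ with $\int_{C_1r^2}^\infty K_t\,dt\leq\frac12r^{2-n}$. Then
$1\leq2r^{n-2}\int_0^{C_1r^2}K_t(p,y)\,dt$ for $y\in B_r(p)$. Since $K_t$ is at
most the heat kernel of $\Delta$, we have
$\iint K_t(p,y)|f(y)-f(p)|^2\leq2t\|\nabla f\|_2^2$. Now integrate in $t$.
\end{proof}

\section{A-Priori Estimates for the Dirac Kernel}
Let $\Xi(y,p)$ be the integral kernel of $(D-\sigma)^{-1}$, and put
$c_n=(n-2)|S^{n-1}|^{1/(n-1)}$. The Euclidean kernels of $D^{-1}$ and
$(-\Delta)^{-1}$ satisfy $|\Xi|^\beta=c_nG$. We show that the corresponding upper
bound survives on $M$.

\begin{Lemma}\label{kernel}
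For every $\delta>0$ we have $|\Xi(y,p)|^\beta\leq(1+\delta)c_nG(y,p)+C_\delta$.
\end{Lemma}
\begin{proof}
Fix a unit spinor $v$ at $p$, and put $\xi=\Xi(\cdot,p)v$ and $w=|\xi|^\beta$. Away
from $p$ we have $D\xi=\sigma\xi$. Where $\xi\neq0$, put $\theta=\nabla\log|\xi|$
and define $Q$ by
\begin{equation}\label{dec}
\nabla_X\xi=-\frac\sigma nX\cdot\xi
+\frac1{n-1}\big(n\la\theta,X\ra\,\xi+X\cdot\theta\cdot\xi\big)+Q_X .
\end{equation}
Then $\sum_ae_a\cdot Q_{e_a}=0$ for an orthonormal frame, and $(Q_X,\xi)=0$. So the
three terms are orthogonal, and
$|\nabla\xi|^2=\frac{\sigma^2}n|\xi|^2+\frac n{n-1}|\nabla|\xi||^2+|Q|^2$. Since
$2-\beta=\frac n{n-1}$, the Weitzenb\"ock formula yields
\begin{equation}\label{kato}
\Delta w\;\geq\;\beta w\Big(\frac{|Q|^2}{|\xi|^2}+\frac R4-\sigma^2\Big).
\end{equation}
Applying the same computation to $(|\xi|^2+s)^{\beta/2}$ and letting $s\to0$, we
see that~\eqref{kato} holds distributionally on $M\setminus\{p\}$. Here the right
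side is taken to be zero where $\xi=0$. In particular $Lw\leq C_0w$ on
$M\setminus\{p\}$.

The leading singularities at $p$ are Euclidean, so $w/G_p\to c_n$. For $c'>c_n$,
the function $w-c'G_p-C_0L^{-1}w$ is a subsolution of $L$ which is bounded above.
It therefore extends across $p$ as a subsolution. Hence
$Lw\leq c_n\delta_p+C_0w$, and Duhamel's formula gives for every $t>0$
\begin{equ}\end{equ}\begin{equation}\label{duh}
w\leq e^{C_0t}\big(c_nG_p+Ct^{-n/2}\|w\|_1\big).
\end{equation}
It remains to bound $\ell=\|w\|_1$, and we may assume $\ell\geq1$. Let $\chi$ be a
cutoff function of $G_p/\ell$, equal to $1$ for $G_p\leq\ell$ and to $0$ for
$G_p\geq2\ell$. By~\eqref{flux}, $\|\nabla\chi\|_2^2\leq C/\ell$. By~\eqref{duh},
$|\xi|\leq C\ell^{1/\beta}$ on the support of $\chi$. Since
$(D-\sigma)(\chi\xi)=\nabla\chi\cdot\xi$, we get
$\|\chi\xi\|_2\leq C\ell^{1/\beta-1/2}$. Thus
$\ell\leq C\|\chi\xi\|_2^\beta+C\|G_p\|_1\leq C\ell^{1-\beta/2}+C$, so $\ell\leq C$.
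Finally take $t$ small in~\eqref{duh}.
\end{proof}
Together with~\eqref{volG}, the lemma gives for every measurable set $F$
\begin{equation}\label{rearr}
\int_F|\Xi(y,z)|\,dy\leq C\mu(F)^{1/n}.
\end{equation}
We next compare the two Green's functions. The estimate should be read against the
size of each term separately, whose integral over $B_r(p)$ is of order $r$.

\begin{Lemma}\label{compare}
Let $\psi$ be a normalized eigenspinor with $|\lambda|\leq\Lambda$, and put
$\xi_p=\Xi(\cdot,p)\psi(p)$. Then for $r\leq1$,
\[ \int_M\int_{B_r(p)}|\nabla G_p\cdot\psi-\xi_p|\,dy\,dp\leq Cr^{3/2}. \]
\end{Lemma}
\begin{proof}
In the sense of distributions,
\[
(D-\sigma)(\nabla G_p\cdot\psi-\xi_p)
=-VG_p\psi-(\lambda+\sigma)\nabla G_p\cdot\psi-2\nabla_{\nabla G_p}\psi .
\]
Put $\rho=1+|\nabla\psi|$ and $k(p,z)=\int_{B_r(p)}|\Xi(y,z)|\,dy$. The integral in
the lemma is then at most
\[ C\iint\big(V|\psi|\,G_p+\rho\,|\nabla G_p|\big)(z)\;k(p,z)\,dz\,dp . \]
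By~\eqref{rearr} and the symmetry of the sets $B_r$, we have $k\leq Cr$ and
$\int k\,dp\leq Cr^n$. Splitting at $G=r^{2-n}$ and using~\eqref{volG} gives
$\int G(p,z)k(p,z)\,dp\leq Cr^2$. By~\eqref{eig}, the first term therefore
contributes at most $Cr^2$.

For the second term, let $q(t)=\max(1,r^{n-2}t)^{1/\beta}$. As
$1<1/\beta<\frac n{n-2}$, the bounds~\eqref{flux} and~\eqref{volG} give
\[
\int\frac{|\nabla G_p|^2}{q(G_p)}\,k\,dz\leq Cr\int_0^\infty\frac{dt}{q(t)}\leq Cr^{3-n},
\qquad \int q(G(p,z))\,k(p,z)\,dp\leq Cr^n .
\]
Since $\|\rho\|_2\leq C$, the Schwarz inequality bounds the second term by
$Cr^{3/2}$.
\end{proof}

The kernel bound also shows that spinors of bounded variation have uniformly
small high-frequency part.
\begin{Lemma}\label{bv}
For every $\eps>0$ there is $t=t(n,A,\eps)>0$ such that
$\|\zeta-e^{-tD^2}\zeta\|_2\leq\eps$ for all smooth $\zeta$ with $|\zeta|\leq1$ and
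$\|D\zeta\|_1\leq1$.
\end{Lemma}
\begin{proof}
For $t\leq1$ put $\zeta_t=\zeta-e^{-tD^2}\zeta$ and $\zeta'=(D-\sigma)^{-1}\zeta_t$.
Then $|\zeta_t|\leq C$, and $\|\zeta'\|_2\leq C\sqrt t$ by the spectral theorem. Let
$\chi$ be a cutoff function of $G_p$, supported in $B_r(p)$ and equal to $1$ near
$p$. Then
\[
|\zeta'(p)|=\Big|\int\Xi(p,y)\,(\chi\zeta_t+\nabla\chi\cdot\zeta')(y)\,dy\Big|
\leq Cr+C_r\sqrt t
\]
by~\eqref{rearr}, Lemma~\ref{kernel} and~\eqref{flux}. Finally,
$\|\zeta_t\|_2^2\leq\int(\zeta,\zeta_t)=\int((D-\sigma)\zeta,\zeta')\leq C\|\zeta'\|_\infty$.
Choose first $r$ and then $t$ small.
\end{proof}
By approximation, the lemma also applies to $1_W\zeta$, where $W$ is open and
$\zeta$ is smooth near $\overline W$. In that case $t$ depends on bounds for
$\Ar(\partial W)$, $\sup_{\overline W}|\zeta|$ and $\int_W|D\zeta|$.

\section{The Graph Argument}
In this section we approximate a given function by one whose Hessian is controlled
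on most of the support of an eigenspinor.

\begin{Lemma}\label{graph}
Let $\psi$ be a normalized eigenspinor with $|\lambda|\leq\Lambda$, let $a>0$, and
let $f$ be smooth with $|f|\leq1$ and $\|\nabla f\|_2\leq\Lambda$. For every
$\tau\geq\tau_0(n)$ there are smooth functions $x:M\to[-1,1]$ and $\chi:M\to[0,1]$
with the following properties, where $C=C(n,A,\Lambda,a)$.
\begin{enumerate}
\item[(i)] $\|x-f\|_2^2+\mu\{|\psi|\geq a,\ \chi<1\}\leq C/\tau$.
\item[(ii)] $\int\rho\,|\nabla x|\leq C\|\rho\|_2+C\tau^{-1/2}$ for all measurable
$\rho:M\to[0,1]$.
\item[(iii)] $|\nabla x|\leq C_\tau$ on $\{\chi>0\}$, and
$\int_{\{\chi>0\}}(|\nabla^2x|^2+|\nabla\chi|^2)\leq C_\tau$.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\em The equation.} Put $\kappa=\tau^{-3/2}$. For a function $h$, let
$\eta=(1+|\nabla h|^2)^{-1/2}$. We solve
\begin{equation}\label{pmc}
H:=\Div(\eta\nabla h)=\tau h-\tau\kappa\,\eta f .
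\end{equation}
Here $H$ is the mean curvature of the graph $\bar M\subset M\times\R$ of $h$. Let
$\nu$ be its upward normal and $\mathrm{II}=\eta\nabla^2h$ its second fundamental
form, and mark intrinsic quantities of $\bar M$ by a bar. Then
$d\mu=\eta\,d\bar\mu$, $\bar\Delta h=\eta H$, $|\bar\nabla h|^2=1-\eta^2$, and
\begin{equation}\label{jac}
\bar\Delta\eta=-\big(|\mathrm{II}|^2+\Ric(\nu,\nu)\big)\eta-\la\bar\nabla H,\bar\nabla h\ra .
\end{equation}
The maximum principle gives $|h|\leq\kappa$, so $|H|\leq2\tau^{-1/2}$. At a minimum
of $\eta$, equation~\eqref{jac} gives $\tau(1-\eta^2)\leq C(M,f)\,\eta$, which is a
gradient bound. These bounds persist if $f$ is replaced by $sf$, $0\leq s\leq1$.
The zeroth order coefficient of the linearization is $-\tau$, so the linearization
is invertible. The continuity method thus yields a smooth solution.

Put $x=h/\kappa$. Multiply~\eqref{pmc} by $x-f$, integrate, and use
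$1-\eta\leq\eta|\nabla h|^2$. This gives
\[
\tfrac12\int\eta|\nabla x|^2+\tau\|x-f\|_2^2
\leq\tfrac12\|\nabla f\|_2^2+2\tau\kappa^2\int\eta|\nabla x|^2 .
\]
Since $\tau\kappa^2=\tau^{-2}$ is small, we obtain
\begin{equation}\label{energy}
\int\eta|\nabla x|^2\,d\mu+\tau\|x-f\|_2^2\leq C,\qquad\bar\mu(\bar M)\leq C .
\end{equation}
Property~(ii) follows by treating $\{|\nabla h|\leq1\}$ and $\{|\nabla h|>1\}$
separately. On the second set $|\nabla x|\leq2\kappa\eta|\nabla x|^2$.

{\em The Weitzenb\"ock formula on the graph.} The Gauss equation and~\eqref{jac}
give the Schoen--Yau identity
\[
\bar R=R+|\mathrm{II}|^2+H^2+2\eta^{-1}\bar\Delta\eta+2\eta^{-1}\la\bar\nabla H,\bar\nabla h\ra .
\]
Insert~\eqref{pmc}, multiply by $\phi^2$ and integrate by parts. With
$q=\bar\nabla\log\eta$, this gives
\begin{align*}
\int\bar R\phi^2\,d\bar\mu={}&\int\Big[\big(R+|\mathrm{II}|^2+H^2+2|q|^2+2\tau\eta|\nabla h|^2\big)\phi^2
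-4\phi\la q,\bar\nabla\phi\ra\Big]d\bar\mu\\
&+2\tau^{-1/2}\int f\big(2\phi\la\bar\nabla\phi,\bar\nabla h\ra
-\phi^2\la q,\bar\nabla h\ra+\phi^2\eta H\big)\,d\bar\mu .
\end{align*}
We have $4|\bar\nabla\phi|^2-4\phi\la q,\bar\nabla\phi\ra+2\phi^2|q|^2
\geq|\bar\nabla\phi|^2+\frac23\phi^2|q|^2$, and for large $\tau$ this absorbs the
derivative terms in the second line. Take $\phi=|\zeta|$ for a spinor $\zeta$ on
$\bar M$. The Weitzenb\"ock formula then yields
\begin{equation}\label{wbgraph}
\int\big(|\bar\nabla|\zeta||^2+|\mathrm{II}|^2|\zeta|^2\big)\,d\bar\mu
+\tau\int|\nabla h|^2|\zeta|^2\,d\mu
\leq C\int\big(|\bar D\zeta|^2+|\zeta|^2\big)\,d\bar\mu .
\end{equation}

{\em Transferring $\psi$ to the graph.} The spinor bundles of $M$ and $\bar M$ are
restrictions of the spinor bundle of $M\times\R$, or of its positive half if $n$ is
odd. We identify them by vertical translation. For an orthonormal frame $\bar e_a$
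of $\bar M$, we have
$\bar D=\sum_a\bar e_a\cdot\nu\cdot\nabla_{\bar e_a}\pm\frac12H$, see~\cite{Ba}. The
normal $\nu$ differs from the vertical by at most $2\eta|\nabla h|$, so
\[ |\bar D\psi-D\psi|\leq C\eta|\nabla h||\nabla\psi|+|H||\psi| . \]
Let $\bar\psi=(\bar D+i)^{-1}(D+i)\psi$ and $\zeta=(\bar D-i)^{-1}(\bar\psi-\psi)$.
Using norms in $L^2(\bar\mu)$, we get from~\eqref{eig} and~\eqref{wbgraph}
\[
\|\bar\psi-\psi\|^2=\int(D\psi-\bar D\psi,\zeta)\,d\bar\mu
\leq C\int|\nabla h||\zeta||\nabla\psi|\,d\mu+C\tau^{-1/2}\|\zeta\|
\leq C\tau^{-1/2}\|\bar\psi-\psi\| .
\]
Thus $\|\bar\psi-\psi\|^2\leq C/\tau$. Also $\|\bar\psi\|+\|\bar D\bar\psi\|\leq C$.

Fix a smooth function $\vartheta:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac14]$
and to $1$ on $[\frac12,\infty)$. Put
$\chi=\vartheta(|\bar\psi|/a)\,(1-\vartheta(|\nabla h|))$. Property~(i) follows
from the last estimate and~\eqref{energy}. On $\{\chi>0\}$ we have
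$|\nabla h|\leq\frac12$ and $|\bar\psi|\geq a/4$. So~(iii) follows
from~\eqref{wbgraph} applied to $\bar\psi$.
\end{proof}

\section{The Blow-Up Argument}
We now study the sets $B_r(p)$ at points where an eigenspinor is almost parallel.
We suppress the index of sequences in this section.

\begin{Def}\label{def:blow}
A {\em blow-up sequence} consists of manifolds $M\in\M(n,A)$, normalized
eigenspinors $\psi$ with bounded eigenvalues, points $p$ with $|\psi(p)|$ bounded
away from zero, and radii $r\to0$, such that
\[
\int_{B_r(p)}\big(|\psi|^2-|\psi(p)|^2\big)^2=o(r^n),\qquad
\int_{B_r(p)}|\nabla\psi|^2=O(r^n),\qquad
\int_{B_r(p)}|\nabla G_p\cdot\psi-\xi_p|=O(r^{3/2}).
\]
\end{Def}
Given such a sequence, we rescale $g$ to $r^{-2}g$, so that $V$, $\lambda$ and
$\sigma$ become $r^2V$, $r\lambda$ and $r\sigma$. We put $u=r^{n-2}G_p$ and
$\xi=r^{n-1}\xi_p/|\psi(p)|$, and we replace $\psi$ by $\psi/|\psi(p)|$. On
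$B=\{u>1\}$, the spinor $\psi$ is then bounded, $|\psi|\to1$ in measure, and
\begin{equation}\label{blow}
\int_B|\nabla\psi|^2\to0,\qquad\int_B|\nabla u\cdot\psi-\xi|\to0,\qquad
w:=|\xi|^\beta\leq(c_n+o(1))\,u .
\end{equation}
The last inequality is Lemma~\ref{kernel}. The bounds~\eqref{flux}
and~\eqref{volG} hold for $u$.

A {\em band} is a set $\{t_1\leq u\leq t_2\}$ with $1<t_1<t_2<\infty$. The letter
$\phi$ denotes a nonnegative function in $C_c^\infty(1,\infty)$. We define a vector
field $Y$ by $\la Y,X\ra=(\xi,X\cdot\psi)$. We write $v(t)=\mu\{u>t\}$, and $v_0(t)$
for the same quantity in $\R^n$. The first lemma is a volume comparison.

\begin{Lemma}\label{volume}
On every band, $Y-\nabla u\to0$ and $|\xi|-|\nabla u|\to0$ in $L^2$. Moreover, for
all $\phi$ and all $t>1$,
\[
\int\phi(u)|\xi|^2\to\int\phi\,dt,\qquad\int_{\{u>t\}}Vu\to0,\qquad
\liminf v(t)\geq v_0(t).
\]
\end{Lemma}
\begin{proof}
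Let $\Phi(t)=\int_1^t\phi$. Testing the equation for $\xi$ with $\Phi(u)\psi$ gives
\[
\int\phi\,dt=\int\big(\xi,(D-\sigma)(\Phi(u)\psi)\big)
=\int\phi(u)\,(\xi,\nabla u\cdot\psi)+o(1)=\int\phi(u)|\xi|^2+o(1).
\]
Here we used~\eqref{blow}, together with the facts that $\xi$ is bounded on bands
and bounded in $L^1(B)$.

On bands, $|\nabla u|$ is bounded in $L^2$, and $|\nabla u|-|\xi|\to0$ in measure.
By~\eqref{flux}, therefore,
\[
\int\phi(u)\big(|\nabla u|-|\xi|\big)^2=\int\phi(u)|\nabla u|^2-\int\phi\,dt+o(1)\leq o(1).
\]
So $|\nabla u|^2$ is equi-integrable on bands. As $Y$ is bounded there and
$Y-\nabla u\to0$ in measure, it follows that $Y-\nabla u\to0$ in $L^2$. It also
follows that $\int\phi(u)|\nabla u|^2\to\int\phi\,dt$, which by~\eqref{flux} is the
claim about $Vu$. Finally $|\xi|^2\leq((c_n+o(1))u)^{2/\beta}$, so
$\liminf v(t)\geq\int_t^\infty(c_ns)^{-2/\beta}\,ds=v_0(t)$.
\end{proof}

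The next lemma says that $u$ cannot be independent of any parallel direction.
\begin{Lemma}\label{rank}
Along a blow-up sequence, there are no bounded smooth fields $\Pi$ of symmetric
endomorphisms of $TM$ such that $\int_B|\nabla\Pi|^2\to0$ and, in measure on every
band, $\Pi Y\to0$ and $\Tr\Pi\to d$ for a constant $d\geq1$.
\end{Lemma}
\begin{proof}
Suppose that $\Pi$ exists. By~\eqref{flux} and~\eqref{blow}, the functions
$t\mapsto\int_{\{u=t\}}w|\nabla u|$ are bounded by $Ct$. Let $I$ be a locally
weak-$*$ limit of a subsequence. By Lemma~\ref{volume}, H\"older's inequality
and~\eqref{volG},
\[
\int_t^{2t}I=\lim\int_{\{t<u<2t\}}|\xi|^{2+\beta}
\geq c\,t^{1+\beta/2}\,t^{\frac{n\beta}{2(n-2)}}=c\,t^2 .
\]
We test~\eqref{kato} with $\phi(u)$. As
$\Delta\phi(u)=\phi''(u)|\nabla u|^2+\phi'(u)Vu$ and $R\geq-o(1)$, we get
\begin{equation}\label{convex}
\limsup\;\beta\int\phi(u)\,w\,\frac{|Q|^2}{|\xi|^2}\;\leq\;\int\phi''I\,dt .
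\end{equation}
Thus $I$ is convex. Since it grows linearly, $I'(t)$ has a finite positive limit as
$t\to\infty$.

By~\eqref{kato} and Caccioppoli's inequality, $\nabla w=\beta w\theta$ is bounded in
$L^2$ on bands. We differentiate $\la\Pi Y,e_a\ra=(\xi,\Pi e_a\cdot\psi)$ and
insert~\eqref{dec}. The symmetry of $\Pi$ gives
$\sum_a(e_a\cdot\theta\cdot\xi,\Pi e_a\cdot\psi)=-\Tr\Pi\,\la\theta,Y\ra$. Hence
\[
\Div(\Pi Y)=\frac{n\la\theta,\Pi Y\ra-\Tr\Pi\,\la\theta,Y\ra}{n-1}
+O(|Q|)+O\big(|\xi|(|\nabla\psi|+|\nabla\Pi|+\sigma)\big).
\]
Multiply by $\phi(u)w$ and integrate. Since $\Pi Y\to0$ in $L^2$ on bands, the left
side tends to zero after integration by parts. The term containing
$\la\theta,\Pi Y\ra$ and the last term also tend to zero. Therefore
\[
\Big|\int\phi(u)\la\nabla w,\nabla u\ra\Big|\leq C\int\phi(u)\,w|Q|+o(1),
\]
with $C$ independent of $\phi$. Integrating by parts and using Lemma~\ref{volume},
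we see that the integral on the left tends to $-\int\phi'I$. On the right we apply
the Schwarz inequality, \eqref{convex} and $\int\phi(u)w|\xi|^2\to\int\phi I$. This
gives
\[
\Big(\int\phi'I\,dt\Big)^2\leq C\int\phi''I\,dt\,\int\phi I\,dt .
\]
Take $\phi=\phi_0(t/T)$ and let $T\to\infty$. The left side grows like $T^2$. On
the right, $\int\phi''I=\int\phi\,dI'\to0$ and $\int\phi I=O(T^2)$. This is a
contradiction.
\end{proof}

For a map $x=(x^1,\ldots,x^n)$, let $\gamma=(\la\nabla x^a,\nabla x^b\ra)$ be its
Gram matrix. The sharp constant in Lemma~\ref{volume} forces a local almost
isometry to be injective on a definite part of $B$.
\begin{Lemma}\label{sheets}
Along a blow-up sequence, let $x:M\to\R^n$ be smooth, and let $\Omega\subset M$ be
smooth domains with
\[
\mu(B\setminus\Omega)\to0,\qquad\Ar(B\cap\partial\Omega)\to0,\qquad
\sup_\Omega|\gamma-1|\to0 .
\]
Then eventually $x$ is injective on an open set $W\subset B\cap\Omega$ with
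$\mu(W)\geq c$ and $\Ar(\partial W)\leq C$. The constants depend only on $n$ and
$A$.
\end{Lemma}
\begin{proof}
Let $\iota$ be the isoperimetric constant of $\R^n$, so that
$v_0(t)^{-\frac{n-2}n}=\frac{n-2}n\iota^2t$. Let $a(t)$ be the area of $\{u=t\}$,
and fix $T$ with $2^{1/n}(T-1)>T$. We claim that eventually there is a regular
value $t\in(1,T)$ with
\begin{equation}\label{level}
a(t)^2<2^{1/n}\iota^2\,v(t)^{2-2/n}.
\end{equation}
Indeed, \eqref{flux} and the Schwarz inequality give $-v'\geq a^2$ at regular
values. If~\eqref{level} failed throughout $(1,T)$, integration would give
$v(T)^{-\frac{n-2}n}\geq2^{1/n}\frac{n-2}n\iota^2(T-1)$. This contradicts
Lemma~\ref{volume}.

Let $U=\Omega\cap\{u>t\}$, and let $\mathfrak n(z)$ be the number of preimages of
$z\in\R^n$ in $U$. Then $\int\mathfrak n=v(t)+o(1)$. By the divergence theorem for
the metric $x^*g_{\R^n}$, the total variation of $\mathfrak n$ is at most
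$a(t)+o(1)$. The sharp $L^1$-Sobolev inequality and~\eqref{level} give
\[
2^{\frac1{n-1}}\big(v(t)-|\{\mathfrak n=1\}|\big)-o(1)
\leq\int\mathfrak n^{\frac n{n-1}}\leq2^{\frac1{2(n-1)}}v(t)+o(1).
\]
As $v(t)\geq v_0(T)-o(1)$, it follows that $|\{\mathfrak n=1\}|\geq c$.

Let $W$ be the set of $y\in U$ which are the only preimage of $x(y)$ in
$\overline U$. It is open, because $x$ is a local diffeomorphism near the compact
set $\overline U$. Its image contains $\{\mathfrak n=1\}\setminus x(\partial U)$,
so its volume is at least $c/2$. A point $y\in U\cap\partial W$ shares its image
with another point of $\overline U$. No such point lies in $U$, since otherwise a
neighborhood of $y$ would miss $W$. So $x$ maps $U\cap\partial W$ injectively into
$x(\partial U)$. Hence $\Ar(\partial W)\leq C\Ar(\partial U)\leq C$.
\end{proof}

\section{Proof of the Structure Theorems}
Fix a sequence $M_i\in\M(n,A)$ and a nonprincipal ultrafilter $\U$. The phrase
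``almost all $i$'' refers to $\U$. We use the Loeb measure $\mu$ on the
ultraproduct of the $M_i$, see~\cite{Lo,ES}. It is a finite countably additive
measure with the following properties.
\begin{itemize}
\item Up to null sets, every measurable set $F$ is the ultraproduct of measurable
sets $F_i\subset M_i$, and $\mu(F)=\lim_\U\mu(F_i)$.
\item For equi-integrable functions $f_i$, the pointwise limit $f=\lim_\U f_i$ is
measurable, and $\int f=\lim_\U\int f_i$.
\end{itemize}
We call a sequence of smooth functions, tensors or spinors {\em tame} if it is
bounded in $L^\infty$ and in $W^{1,2}$. Let $\mathcal A$ be the $\sigma$-algebra
generated by the null sets and the limits of tame functions. These limits form an
algebra closed under composition with smooth functions. So for $F\in\mathcal A$,
the function $1_F$ can be approximated in $L^2$ by tame functions with values in
$[0,1]$.

Let $J$ be the set of indices $j$ for which $\lim_\U\lambda_{i,j}$ is finite. For
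$j\in J$ the sequence $\psi_{i,j}$ is tame, after we discard a set of indices $i$
not in $\U$. We define the {\em thick part} by
\[ \T=\bigcup_{j\in J}\big\{\lim\nolimits_\U|\psi_{i,j}|>0\big\}\;\in\;\mathcal A . \]

\begin{Def}
A {\em chart} is a sequence of open sets $W_i\subset M_i$ and smooth maps
$x_i:M_i\to\R^n$, injective on $W_i$, such that for some $C$ and some $j\in J$
\[
\Ar(\partial W_i)+\int_{W_i}|\nabla^2x_i|^2\leq C,\qquad
|x_i|+|\gamma|+|\gamma^{-1}|+|\psi_{i,j}|^{-1}\leq C\ \text{ on }\overline{W_i}.
\]
\end{Def}
Every chart belongs to $\mathcal A$. Indeed, by Lemma~\ref{bv} the function
$1_{W_i}|\psi_{i,j}|^2$ is uniformly approximated in $L^2$ by the tame functions
$(e^{-tD^2}(1_{W_i}\psi_{i,j}),\psi_{i,j})$.

Charts can be {\em subdivided}. Suppose that $f_i$ is smooth and bounded on $W_i$,
with $\int_{W_i}|\nabla f_i|\leq C$. By the co-area formula, we can cut along
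finitely many regular level sets of bounded area. This gives finitely many charts,
on each of which $f_i$ oscillates by less than a prescribed amount.

\begin{Prop}\label{atlas}
Up to a null set, $\T$ is a countable disjoint union of charts.
\end{Prop}
\begin{proof}
Take a countable family of charts whose union has maximal measure. We make them
disjoint by removing from each chart the closures of its predecessors. The part $F$
of $\T$ which they miss belongs to $\mathcal A$. Suppose that $\mu(F)>0$. We
construct a chart which meets $F$ in positive measure, contradicting maximality.
Shrinking $F$, we may assume that $|\psi|\geq a>0$ on $F_i$ for one of the
eigenspinors $\psi=\psi_{i,j}$ with $j\in J$.

{\em Step 1: Typical points.} Let finitely many tame functions or tensors be given.
By Lemma~\ref{poinc} and the approximation of $1_F$ by tame functions,
\[ \lim_{r\to0}\,\lim\nolimits_\U\;r^{-n}\int_{F_i}\mu(B_r(p)\setminus F_i)\,dp=0 . \]
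We also have $\int\!\!\int_{B_r(p)}\rho\,dy\,dp\leq Cr^n\|\rho\|_1$ for $\rho\geq0$.
Combine these facts with Lemmas~\ref{poinc} and~\ref{compare} and Chebyshev's
inequality. For each small $r$ and almost all $i$, we find $p_i\in F_i$ which
satisfies the conditions of Definition~\ref{def:blow}, as well as
\[
\mu(B_r(p_i)\setminus F_i)=o(r^n),\qquad
\int_{B_r(p_i)}|f-f(p_i)|^2=o(r^n),\qquad\int_{B_r(p_i)}|\nabla Z|^2=O(r^n)
\]
for the given functions $f$ and the given functions or tensors $Z$. Here $o$ and
$O$ refer to $r\to0$ and are uniform in $i$. Any choice of one such index $i$ for
each $r$ in a null sequence gives a blow-up sequence.

{\em Step 2: There are $n$ independent gradients.} Call a sequence $(x,\chi)$ a
{\em regular pair} if $x$ is bounded, $0\leq\chi\leq1$, and
Lemma~\ref{graph}(iii) holds with a constant independent of $i$. Then
$\chi\nabla x$ is tame. Let $k\geq0$ be maximal such that, for some regular pairs
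$(x^1,\chi_1),\ldots,(x^k,\chi_k)$, the Gram determinant of the fields
$X_b=\chi_b\nabla x^b$ has a positive limit on a subset of $F$ of positive measure.
Shrinking $F$ within $\mathcal A$, we may assume that this determinant is bounded
below on $F_i$. Cutting off in the determinant, we obtain a tame symmetric field
$\Pi$ which on $F_i$ is the orthogonal projection onto
$\{X_1,\ldots,X_k\}^\perp$. By maximality, $\lim_\U|\Pi\chi\nabla x|=0$ almost
everywhere on $F$ for every regular pair.

We claim that for all tame functions $f$ and tame vector fields $Z$,
\begin{equation}\label{weak}
\lim\nolimits_\U\int_{F_i}\la\nabla f,\Pi Z\ra=0 .
\end{equation}
We may assume $|f|\leq1$. Let $(x,\chi)$ be given by Lemma~\ref{graph}. The set
$F\cap\{\chi=1\}$ contributes nothing to $\lim_\U\int_{F_i}\la\nabla x,\Pi Z\ra$.
By~(i) and~(ii) of that lemma, the rest of $F$ contributes $O(\tau^{-1/2})$. For a
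tame function $\rho$ with values in $[0,1]$, integration by parts and~(ii) give
\[
\Big|\int_{F_i}\la\nabla(x-f),\Pi Z\ra\Big|
\leq\|x-f\|_2\,\|\Div(\rho\,\Pi Z)\|_2+C\|1_{F_i}-\rho\|_2+C\tau^{-1/2}.
\]
Take $\lim_\U$, then let $\tau\to\infty$, and then let $\rho\to1_F$. This
proves~\eqref{weak}.

Now suppose that $k<n$, and apply Step~1 with $\Pi$ as the given tensor. Choose
functions $\phi_l$ equal to $1$ on $[1+1/l,l]$, with primitives $\Phi_l$. For fixed
$r$, the sequences $f=\Phi_l(u)$ and $Z=\phi_l(u)Y$ are tame. This follows
from~\eqref{flux}, Lemma~\ref{kernel} and~\eqref{ell} applied to $\phi_l(u)\xi$.
By~\eqref{weak}, we can choose the indices $i$ so that along the rescaled blow-up
sequence
\[ \int_{F_i}\phi_l(u)^2\la\nabla u,\Pi Y\ra\to0\qquad\text{for every }l . \]
By Lemma~\ref{volume}, we may replace $\nabla u$ by $Y$. Since $\Pi$ is a
projection on $F_i$ and $\mu(B\setminus F_i)\to0$, we get $\Pi Y\to0$ in measure on
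bands. Also $\Tr\Pi=n-k$ on $F_i$, and $\int_B|\nabla\Pi|^2=O(r^2)$. This
contradicts Lemma~\ref{rank}. Hence $k=n$.

{\em Step 3: Construction of the chart.} Let $x=(x^1,\ldots,x^n)$. Put
$\chi=\vartheta(C\chi_1\cdots\chi_n|\psi|^2)$, with $C$ so large that $\chi=1$ on
$F_i$. Then $\chi$ and the entries of $\chi^2\gamma$ are tame, and we apply Step~1
to them. After rescaling, we compose $x$ with a linear map so that $\gamma(p_i)=1$.
The smooth function $e=(1-\chi)^2+|\chi^2\gamma-1|^2$ satisfies
$\int_B(e+|\nabla e|)\leq\delta_r$, where $\delta_r\to0$ as $r\to0$. By the co-area
formula, there is a regular value $s\in(\sqrt{\delta_r},2\sqrt{\delta_r})$ for
which $\Omega=\{e<s\}$ satisfies the hypotheses of Lemma~\ref{sheets}.

The conclusion of that lemma then holds for some fixed small $r$ and almost all
$i$. Otherwise we could select a blow-up sequence violating it. We may take $r$ so
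small that $\mu(B\setminus F_i)\leq c/2$, where $c$ is the constant of that lemma.
In the original scale, the sets $W$ form a chart which meets $F$ in positive
measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that for some $\eps$ there are manifolds $M_i$ which contain no set as in
the theorem with $\Ar(\partial W)\leq i$. By Proposition~\ref{atlas}, finitely many
disjoint charts cover $\T$ up to a set of arbitrarily small measure. We subdivide
them until $\gamma$ is nearly constant on each piece, and compose $x$ with a linear
map on each piece. Their union $W_i$ is then $\eps$-flat, and $\Ar(\partial W_i)$
is bounded.

Let $\Lambda^2=2/\eps$. The number of eigenvalues in $[-\Lambda,\Lambda]$ is
bounded, and for almost all $i$ their indices lie in $J$. The corresponding
eigenspinors are bounded, and their limits vanish outside $\T$. So we can arrange
that
\[ \sum_{|\lambda_{i,j}|\leq\Lambda}\int_{M_i\setminus W_i}|\psi_{i,j}|^2\leq\frac\eps2
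\qquad\text{for almost all }i. \]
Split a spinor $\zeta$ into its components with eigenvalues inside and outside
$[-\Lambda,\Lambda]$. The Schwarz inequality gives
$\int_{M_i\setminus W_i}|\zeta|^2\leq\eps\|\zeta\|_2^2+2\Lambda^{-2}\|D\zeta\|_2^2$.
This is~\eqref{thin}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We have $1\in J$, so $\mu(\T)>0$ by~\eqref{eig}. Let $W_{i,\alpha}$ be the charts
of Proposition~\ref{atlas}. On a chart, let $\psi$ be the eigenspinor which is
bounded away from zero. The spinor representation is irreducible, so the spinors
$\nabla x^{a_1}\cdots\nabla x^{a_l}\cdot\psi$ span the spinor bundle. After
subdivision, a fixed choice of $N$ of them is uniformly independent. The
Gram--Schmidt process gives a unitary frame $E_1,\ldots,E_N$ with
$\int_{W_i}|\nabla E_l|^2\leq C$.

Suppose that $f_i$ is smooth near $\overline{W_i}$ and bounded, with
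$\int_{W_i}|\nabla f_i|^2\leq C$. Then $f_i\circ x_i^{-1}$, extended by zero, is a
special function of bounded variation whose jump set has bounded area. By
Ambrosio's theorem~\cite[Theorems 4.7, 4.8]{AFP}, it converges along $\U$ in
$L^2(\R^n)$, and its approximate gradient converges weakly in $L^2$. We apply this
to the constant $1$, to $\gamma$, to the matrices $c_i^a$ of Clifford
multiplication by $\nabla x^a$, and to the components of $\psi_{i,j}$ for $j\in J$.
The limits define $O_\alpha$, $g$, $c^a$ and $\psi_j$. This proves~(i), and
$\vol(X)=\mu(\T)$.

In our frames $D=c_i^a\partial_a+b_i$, with $b_i$ bounded in $L^2$. Taking for $b$
the weak limit of $b_i$ gives~(iii) for $j\in J$. The $\psi_j$ with $j\in J$ are
orthonormal, because the charts exhaust $\T$.

To prove completeness, let $\varphi\in C_c^\infty(\R^n,\C^N)$. By Lemma~\ref{bv},
the spinors $1_{W_{i,\alpha}}\sum_l\varphi^l(x)E_l$ are approximated in $L^2$,
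uniformly in $i$, by combinations of boundedly many eigenspinors with bounded
eigenvalues. So $1_{O_\alpha}\varphi$ lies in the closed span of the $\psi_j$ with
$j\in J$, and these form a basis. As $L^2(X)$ is infinite-dimensional, $J$ contains
all indices. This proves~(ii). Only countably many limits along $\U$ are involved,
all in metrizable spaces, so one subsequence realizes them all.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
(a) The eigenvalue bounds follow from Theorem~\ref{thm2}(ii) by contradiction. For
$\eps\leq\frac12(1+\Lambda^2)^{-1}$, inequality~\eqref{thin} gives
$\int_W|\psi_1|^2\geq\frac12$. Now use~\eqref{eig}.

(b) Let $\Psi_i:M_i\to M_0$ be maps as in the statement, and let
$\Psi=\lim_\U\Psi_i$. Arguing as for Theorem~\ref{thm1}, it suffices to show that
$\mu(\T)\geq\vol(M_0)$. Let $B'\subset M_0$ be a closed ball of small radius
$\delta$, and put $F_i=\Psi_i^{-1}(B')$. We compose $\Psi_i$ with a
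$C/\delta$-Lipschitz map $M_0\to S^n$ which has large fixed degree and is constant
outside $B'$.

The argument of Vafa and Witten~\cite{VW,At} now gives a $\C^l$-valued spinor
$\zeta\neq0$, with $l=l(n)$, such that
\begin{equation}\label{vw}
|(D-\sigma)\zeta|\leq C\delta^{-1}1_{F_i}|\zeta| .
\end{equation}
We recall the argument. Twist $D$ by the pull-back of a linear path of connections
on $S^n\times\C^l$ which starts at the trivial connection.
\begin{itemize}
\item For odd $n$, the path ends at the gauge transform of the trivial connection
by a generator of $\pi_n(U(l))$. The spectral flow is nonzero.
\item For even $n$, the path ends at the direct sum connection on a Bott bundle and
its complement. The spectrum is symmetric along the path. We have
$|\hat A(M_i)|\leq\dim\ker D\leq C$. So for large degree, the index theorem gives
more zero modes at the end than there are eigenvalues in $[-1,1]$ at the start.
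\end{itemize}
In both cases $\sigma$ is an eigenvalue somewhere along the path, which
gives~\eqref{vw}.

Normalize $\zeta$ by $\int_{F_i}|\zeta|^2=\delta^2$. By~\eqref{vw}, the choice of
$\sigma$ and~\eqref{ell}, the norms $\|D\zeta\|_2$ and $\|\zeta\|_{2n/(n-2)}$ are
bounded independently of $i$ and $\delta$. In particular $\lim_\U|\zeta|$ vanishes
almost everywhere outside $\T$. H\"older's inequality gives
$\mu(\T\cap\Psi^{-1}(B'))\geq c\,\delta^n$. Hence
$\Psi_*(\mu|_\T)\geq c\vol_{M_0}$.

As in the previous proof, the maps $\Psi_i$ converge in the charts to a map
$\bar\Psi:X\to M_0$, with $\bar\Psi_*\vol_g=\Psi_*(\mu|_\T)$. Its approximate
differential is a weak limit, so it has norm at most $1$. There is a
$\sigma$-compact set $X'\subset X$ of full measure which is a countable union of
sets on which $\bar\Psi$ is Lipschitz. The measure $\bar\Psi_*\vol_g$ is
concentrated on $\bar\Psi(X')$, so this set has full volume in $M_0$. The area
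formula gives $\vol(M_0)\leq\vol(X)=\mu(\T)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By scaling we may assume $m=1$. Let $h=\|1-P_x\|^2$. It is shown
in~\cite[Sections 2 and 4]{FK} that $|\psi^j|\leq1$, that $h\to0$ at infinity, that
$\|\nabla h\|_2\leq C$, and that $\|f\|_{2n/(n-2)}\leq Ck^{-1}\|\nabla f\|_2$ for
functions $f$ tending to zero at infinity. So for a suitable regular value
$s\in(\eps/4,\eps/2)$, the compact set $K=\{h\geq s\}$ has volume, boundary area
and capacity at most $C(n,k,\eps)$. Cutting off in $h$, we obtain spinors $\zeta^j$
supported in $K$ and equal to $\psi^j$ on $E$, with
$\|\zeta^j\|_2+\|D\zeta^j\|_2\leq C$.

By the density theorem~\cite[Section 3.3]{Le}, the metric $g$ can be approximated,
uniformly on $M$ and in $C^1$ on $K$, by metrics with $R\geq0$ which near infinity
have the form $U^{4/(n-2)}g_{\R^n}$ with $U$ harmonic. The Sobolev inequality and
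the bounds on $K$ and $\zeta^j$ persist under this approximation. So we may assume
that $g$ has this form.

Let $w$ be the capacitary potential of $K$. Put $\varphi=\Theta(w)$, where $\Theta$
is smooth and concave, $\Theta(t)=2t$ near $0$, and $\Theta=1$ near $1$. Then
$\varphi$ is smooth and superharmonic. The metric $\hat g=\varphi^{4/(n-2)}g$
therefore has nonnegative scalar curvature. It has bounded volume, and it equals
$g$ on $K$. Near infinity, $\varphi U$ is a positive decaying Euclidean harmonic
function. By the Kelvin transform, $\hat g$ extends smoothly to the one-point
compactification $\hat M$.

The form $\int(|\nabla f|^2+\frac\beta4Rf^2)$ and the norm $\|f\|_{2n/(n-2)}$ are
conformally invariant. Hence $\hat M\in\M(n,A)$ with $A=A(n,k,\eps)$. Apply
Theorem~\ref{thm1} with a sufficiently small parameter, intersect $W$ with the
interior of $K$, and use~\eqref{thin} for the spinors $\zeta^j$. Since
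$\Tr P_x=\sum_j|\zeta^j|^2$ on $E$, the result follows.
\end{proof}

\end{document}
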